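# NEAR-IDEAL MODEL SELECTION BY $\ell_1$ MINIMIZATION AT THE OPTIMAL SPARSITY LEVEL

Claude

*Autonomous unpublished manuscript*

We study the lasso in the linear model $y=X\beta+z$ with a fixed $n\times p$ design. Candès and Plan proved that its squared prediction error is $O(\sigma^2S\log p)$ under three assumptions: the coherence of $X$ is $O(1/\log p)$, the vector $\beta$ has $S\lesssim p/(\|X\|^2\log p)$ nonzero entries, and both their positions and their signs are random.

Under the same coherence assumption, we prove that the error is $O(\sigma^2S\log(ep/S))$ whenever $S\log(ep/S)\lesssim p/\|X\|^2$. Only the support is random; the signs and amplitudes may be chosen adversarially once it is drawn. The bound is part of an oracle inequality with leading constant one, and it attains the asymptotically sharp value $2\sigma^2S\log(p/S)$. Examples show that the order of neither hypothesis can be improved in general. One consequence is that $\ell_1$ minimization exactly recovers any combination of $cn$ randomly placed spikes and sinusoids in dimension $n$.

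## 1. Introduction.

Suppose that we observe

$$y=X\beta+z,\qquad z\sim\mathcal N(0,\sigma^2\mathrm{Id}),\tag{1.1}$$

where $X$ is a real $n\times p$ matrix, and that we wish to estimate $X\beta$. If $\beta$ has $S$ nonzero entries at known positions, least squares has risk at most $S\sigma^2$. When the positions are unknown, the standard tractable procedure is the lasso [22], whose estimate $\hat\beta$ is any solution of

$$\min_{b\in\mathbb R^p}\ \tfrac12\|y-Xb\|_2^2+\lambda\sigma\|b\|_1.\tag{1.2}$$

Candès and Plan [4, Theorem 1.2] showed that the lasso is nearly as accurate as the ideal estimator for most sparse vectors. If the predictors have pairwise correlations $O(1/\log p)$, if $S\le cp/(\|X\|^2\log p)$, and if the support and signs of $\beta$ are random, then the squared error is $O(\sigma^2S\log p)$ with high probability.

This falls short of what is known for Gaussian designs in three ways. There, the signs need not be random, the sparsity can grow until $S\log(p/S)$ is of order $n$, and the rate is $\sigma^2S\log(p/S)$. In this paper we close all three gaps for deterministic designs, without strengthening the coherence assumption.

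### 1.1. The coherence property.

Throughout, $p\ge3$, the columns $X_j$ have unit norm, and $\|X\|$ is the operator norm. We write

$$\mu=\max_{i\ne j}|\langle X_i,X_j\rangle|,\qquad \theta=\frac{S\|X\|^2}{p},\qquad L=\log\frac{ep}{S}.$$

For a tight frame, $\theta=S/n$. The letters $c,C$ denote positive numerical constants, and $c_0$ is a sufficiently small one that is fixed by the proofs.

**DEFINITION 1.1.** Let $0<\varepsilon\le1/4$. The pair $(X,S)$ is *$\varepsilon$-admissible* if

$$\mu\le\frac{c_0\varepsilon}{\log p}\quad\text{and}\quad S\log\frac{ep}{S}\le c_0\varepsilon^2\frac{p}{\|X\|^2},\tag{1.3}$$

or if

$$\mu\le\frac{c_0\varepsilon\log(1/\theta)}{\log p}\quad\text{and}\quad\theta\le\Big(\frac{c_0\varepsilon}{\log p}\Big)^4.\tag{1.4}$$

The main case is (1.3), whose first half is the coherence property of [4]. The alternative (1.4) trades sparsity for coherence. For instance, it allows a small constant coherence when $S\|X\|^2\le p^{0.99}$ and $p$ is large.

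### 1.2. Sparse model selection.

Our only model assumption is that the support is random.

**THEOREM 1.2.** *Let $0<a\le1$, and suppose that $(X,S)$ is $(a/5)$-admissible. Draw $I$ uniformly among the subsets of $\{1,\dots,p\}$ of size $S$, independently of $z$. For each $t>0$, with probability at least $1-p^{-2}-e^{-t}$,*

$$\|X\hat\beta-X\beta\|_2^2\le\sigma^2\Big[(1+a)\lambda\sqrt S+4\sqrt S+\sqrt{2t}\Big]^2\tag{1.5}$$

*simultaneously for all $\beta$ supported on $I$ and all $\lambda\ge(1+a)\sqrt{2L}$.*

Three choices of the parameters are of interest.

- *The universal tuning.* Take $\lambda=2\sqrt{2\log p}$, $a=1/3$ and $t=2\log p$. The error is at most $46\cdot(2\log p)\,S\sigma^2$ with probability $1-2p^{-2}$. This is the conclusion of [4, Theorem 1.2], now valid for all signs and on the larger range (1.3).
- *The optimal rate.* Take $\lambda=2\sqrt{2L}$, $a=1$ and $t=2\log p$. Since $SL\ge\log p$, the error is at most $C\sigma^2S\log(ep/S)$ with the same probability. Section 3.2 shows how to attain this rate without knowing $S$.
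- *The sharp constant.* Suppose that $\mu\log p\to0$ and $\theta L\to0$. Let $a\to0$ slowly, and take $\lambda=(1+a)\sqrt{2L}$ and $t=\sqrt L$. With probability tending to one, the error is at most $(2+o(1))\sigma^2S\log(p/S)$. This is the asymptotic minimax risk for an orthogonal design [10].

For an incoherent tight frame, the sparsity condition reads $S\log(ep/S)\le cn$. In the dictionary of spikes and sinusoids, where $p=2n$ and $\mu\le\sqrt{2/n}$, it permits $S=cn$ for large $n$. The range in [4] is $S\le cn/\log n$.

### 1.3. Exact recovery.

Theorem 1.2 rests on a geometric property of random supports. Write $h_I$ for the restriction of $h$ to $I$. We call a set $I$ of size $S$ *$\varepsilon$-compatible* if

$$\|h_I\|_1\le\varepsilon\|h\|_1+(1+2\varepsilon)\sqrt S\,\|Xh\|_2\qquad\text{for all }h\in\mathbb R^p.\tag{1.6}$$

This is a form of the compatibility condition of [24].

**THEOREM 1.3.** *If $(X,S)$ is $\varepsilon$-admissible, then a uniformly random set of size $S$ is $\varepsilon$-compatible with probability at least $1-p^{-2}$.*

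To see what this gives for signal recovery, let $I$ be $(1/4)$-compatible, let $\beta$ be arbitrary, and assume only that $\|z\|_2\le\omega$. Let $\tilde\beta$ minimize $\|b\|_1$ subject to $\|y-Xb\|_2\le\omega$. Then $h=\tilde\beta-\beta$ obeys $\|Xh\|_2\le2\omega$ and $\|h\|_1\le2\|h_I\|_1+2\|\beta_{I^c}\|_1$, so (1.6) yields

$$\|\tilde\beta-\beta\|_1\le4\|\beta_{I^c}\|_1+12\sqrt S\,\omega.$$

In particular, without noise, every vector supported on $I$ is recovered exactly.

### 1.4. General model selection.

Now let $y=f+z$, where $f\in\mathbb R^n$ is arbitrary. Let $P[I]$ be the orthogonal projection onto the span of the columns indexed by $I$.

**THEOREM 1.4.** *Let $0<a\le1$, let $I$ be an $(a/5)$-compatible set of size $S$, and let $S\le S'\le p$. For each $t>0$, with probability at least $1-e^{-t}$ over the noise,*

$$\|X\hat\beta-f\|_2^2\le\|f-P[I]f\|_2^2+\sigma^2\Big[(1+a)\lambda\sqrt S+4\sqrt{S'}+\sqrt{2t}\Big]^2\tag{1.7}$$

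*simultaneously for all $f$ and all $\lambda\ge(1+a)\sqrt{2\log(ep/S')}$.*

Theorem 1.2 follows from Theorems 1.3 and 1.4 with $S'=S$.

For fixed $f$ and $\lambda$, we may apply (1.7) to the best compatible set, and almost all sets of an admissible size are compatible. Suppose in particular, as in [4, Theorem 1.4], that the ideal model $I_0$ is uniformly distributed with admissible size $S$. Then, for $\lambda=2\sqrt{2L}$,

$$\|X\hat\beta-f\|_2^2\le\|f-P[I_0]f\|_2^2+C\sigma^2S\log(ep/S)$$

with probability $1-2p^{-2}$. The factor in front of the approximation error drops from $1+\sqrt2$ to $1$, and nothing is assumed about the signs of the ideal approximation.

### 1.5. Organization of the paper.

Section 2 shows that the hypotheses are sharp. Section 3 contains the proofs of the theorems, with the main argument in Section 3.4. Section 4 discusses earlier work and the questions that remain.

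## 2. Optimality.

Some restriction on the support is necessary, by the example in [4, Section 2.1]. We show here that both halves of (1.3) are needed as well, however $\lambda$ is chosen.

Let $X_0$ be an $m\times d$ matrix with unit columns and $m\le d$. Put $p=2d$ and, for $0<\eta<1$,

$$X=\begin{bmatrix}\sqrt{1-\eta^2}\,X_0&0\\ \eta\,\mathrm{Id}_d&0\\0&\mathrm{Id}_d\end{bmatrix}.\tag{2.1}$$

The columns of $X$ have unit norm, and its coherence and norm are at most those of $X_0$. Given $\beta\in\mathbb R^p$, let $J$ be the part of its support in $\{1,\dots,d\}$. We call $\beta$ *obstructed* if some $h\in\ker X_0$ obeys

$$\langle\operatorname{sgn}(\beta_J),h_J\rangle+\|h_{J^c}\|_1<0.\tag{2.2}$$

**LEMMA 2.1.** *Given $X_0$, one can choose $\eta$ and $A$ with the following property. If $\beta$ is obstructed and has at most $p/4$ nonzero entries, all of modulus at least $A\sigma$, then*

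$$\inf_{\lambda>0}\|X\hat\beta-X\beta\|_2^2\ge cp\sigma^2$$

*with probability tending to one as $p\to\infty$, uniformly in $X_0$ and $\beta$.*

**PROOF.** Take $\sigma=1$ and $A>\sqrt p/\eta$. We may assume that $\|z\|_2\le2\sqrt p$. Consider any $\lambda$ for which the squared error is at most $p$. Then $|\hat\beta_j-\beta_j|\le\sqrt p/\eta$ for $j\le d$, so $\hat\beta$ and $\beta$ have the same signs on $J$.

Optimality gives $X^*(y-X\hat\beta)=\lambda\zeta$, where $\zeta$ is a subgradient of the $\ell_1$ norm at $\hat\beta$. Scale $h$ so that the left side of (2.2) equals $-1$, and pad it with zeros. Then $\langle\zeta,h\rangle\le-1$, whence

$$\lambda\le\|y-X\hat\beta\|_2\|Xh\|_2\le3\sqrt p\,\eta\|h\|_2.$$

There are finitely many sign patterns, so one choice of $\eta$ forces $\lambda\le1$ for all of them.

On the last block, the lasso is soft thresholding at level $\lambda$. At least $p/4$ coordinates of $\beta$ vanish there, and each contributes at least $(|g|-1)_+^2$ to the error, where $g$ is the corresponding noise entry. The law of large numbers completes the proof. $\square$

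### 2.1. For the sparsity level.

Fix a large integer $\rho$, and let $m\to\infty$ with $d=\rho m$. Obtain $X_0$ by normalizing the columns of a standard Gaussian matrix. Put $S=\lceil C_1m/\log\rho\rceil$, where $C_1$ is a large numerical constant and $\rho$ is large enough that $S\le m$. Draw $I$ uniformly and let $J=I\cap\{1,\dots,d\}$.

Standard Gaussian estimates show that, with probability tending to one,

$$\|X_0\|^2\le36\rho,\qquad\mu=O\big(\sqrt{\log p/m}\big),\qquad|J|\ge S/3,\qquad\|(X_0)_J\|\le6.$$

Gluskin's theorem [11] (see also [15]) states that, also with probability tending to one,

$$\|X_0^*u\|_\infty\ge c\sqrt{\log\rho/m}\,\|u\|_2\qquad\text{for all }u\in\mathbb R^m.$$

Suppose that some $\beta$ with support $I$ is not obstructed. By linear programming duality, there is a $u$ with $(X_0^*u)_J=\operatorname{sgn}(\beta_J)$ and $\|X_0^*u\|_\infty\le1$. Then

$$S/3\le|J|\le36\|u\|_2^2\le Cm/\log\rho,$$

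which is false when $C_1$ is large.

By Fubini's theorem we may fix $X_0$. For the resulting design (2.1), the coherence is very small and $\theta L$ is bounded by a numerical constant. Yet, for most supports and large amplitudes, the error is at least $cp\sigma^2$, while $SL\le Cp/\rho$. As $\rho$ is arbitrary, the sparsity condition in (1.3) is sharp up to its constant.

### 2.2. For the coherence.

Let $4p^{3/4}\le S\le p/4$, and put

$$k=\Big\lfloor\frac{\log p}{2\log(4p/S)}\Big\rfloor\ge2.$$

Let $X_0$ be block diagonal with $\lfloor d/k\rfloor$ blocks, each consisting of the $k$ vertices of a centered regular simplex in $\mathbb R^{k-1}$. Pad it with an identity block if necessary. Then

$$\|X\|^2\le2,\qquad\mu\le\frac1{k-1}\le C\,\frac{\log(p/S)}{\log p}.$$

Give $\beta$ a random support of size $S$ and random signs. With probability tending to one, the support can be coupled to contain a set that includes each index independently with probability $S/(2p)$. A given block lies in that set and has all signs positive with probability $(S/4p)^k\ge p^{-1/2}$. Hence some block does so with probability tending to one. Its columns sum to zero, so minus its indicator vector obeys (2.2), and Lemma 2.1 applies.

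Taking $S$ to be a small constant times $p$ shows that the order $1/\log p$ in (1.3) cannot be improved. For designs of bounded norm and $4p^{3/4}\le S\le p/(\log p)^5$, the example shows that the coherence bound in (1.4) is sharp up to its constant.

## 3. Proofs.

By rescaling, we assume that $\sigma=1$. We write

$$G=X^*X,\qquad H=G-\mathrm{Id},\qquad B=\|X\|^2,\qquad\delta=S/p.$$

Thus $\theta=\delta B$ and $\|H\|\le B$. The entries of $H$ are at most $\mu$ in modulus, and each row of $H$ has squared norm at most $B$.

### 3.1. Preliminaries.

We use four standard facts. Below, the $\delta_i$ are Bernoulli variables with mean $\delta$, the $\xi_i$ are random signs, and all are independent.

*Symmetrization and contraction* [14, Lemma 6.3 and Theorem 4.12]. If $\mathcal A\subset\mathbb R^p$ is bounded and $\Phi:\mathbb R_+\to\mathbb R_+$ is convex and nondecreasing, then

$$\mathbb E\,\Phi\Big(\sup_{x\in\mathcal A}\Big|\sum_i(\delta_i-\delta)|x_i|\Big|\Big)\le\mathbb E\,\Phi\Big(4\sup_{x\in\mathcal A}\Big|\sum_i\delta_i\xi_ix_i\Big|\Big).\tag{3.1}$$

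*Suprema of nonnegative sums.* Let $\mathcal A\subset[0,b]^p$ and $Z=\sup_{x\in\mathcal A}\sum_i\delta_ix_i$. Then $Z/b$ is self-bounding, and [3, Theorem 6.12] gives $\mathbb Ee^{Z/b}\le e^{(e-1)\mathbb EZ/b}$. Consequently,

$$\mathbb P(Z>2\,\mathbb EZ+bt)\le e^{-t}.\tag{3.2}$$

*Gaussian inequalities.* The Gaussian measure of an intersection of symmetric slabs is at least the product of their measures [19]. A 1-Lipschitz function of a standard Gaussian vector deviates from its mean by $x$ or more, in a given direction, with probability at most $e^{-x^2/2}$ [3, Theorem 5.6].

*The exponential martingale inequality.* A continuous martingale $M$ with $M(0)=0$ and quadratic variation $\langle M\rangle$ obeys

$$\mathbb P\big(M(1)\ge x,\ \langle M\rangle(1)\le v\big)\le e^{-x^2/(2v)}.\tag{3.3}$$

### 3.2. Proof of Theorem 1.4.

We first split the noise. Put $\nu=\sqrt{2\log(ep/S')}$ and

$$\mathcal K=\{u\in\mathbb R^n:\ \|X_I^*u\|_\infty\le1,\ \|X_{I^c}^*u\|_\infty\le\nu\}.$$

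A standard normal variable $g$ obeys $\mathbb P(|g|\le1)\ge e^{-1/2}$ and $\mathbb P(|g|>\nu)\le S'/(ep)$. The slab inequality therefore gives

$$\mathbb P(z\in\mathcal K)\ge e^{-S/2}\big(1-S'/(ep)\big)^p\ge e^{-S'}.$$

Apply Gaussian concentration to $\operatorname{dist}(z,\mathcal K)$. The lower tail shows that its mean is at most $\sqrt{2S'}$. The upper tail then shows that, with probability at least $1-e^{-t}$,

$$z=z'+z'',\qquad z'\in\mathcal K,\qquad\|z''\|_2\le\sqrt{2S'}+\sqrt{2t}.$$

The rest of the argument is deterministic. Choose $b$ supported on $I$ with $Xb=P[I]f$, and put $h=\hat\beta-b$. We have $X^*(y-X\hat\beta)=\lambda\zeta$ for a subgradient $\zeta$ of the $\ell_1$ norm at $\hat\beta$, and

$$\langle\zeta,h\rangle\ge\|\hat\beta\|_1-\|b\|_1\ge\|h_{I^c}\|_1-\|h_I\|_1.$$

It follows that

$$\langle X\hat\beta-f,Xh\rangle=\langle z,Xh\rangle-\lambda\langle\zeta,h\rangle\le(\lambda+1)\|h_I\|_1-(\lambda-\nu)\|h_{I^c}\|_1+\|z''\|_2\|Xh\|_2.$$

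With $\varepsilon=a/5$, inequality (1.6) implies

$$\|h_I\|_1\le\frac a4\|h_{I^c}\|_1+(1+a)\sqrt S\,\|Xh\|_2.$$

Since $\lambda-\nu\ge a\lambda/2\ge a(\lambda+1)/4$, the terms in $\|h_{I^c}\|_1$ have a nonpositive sum. Hence $\langle X\hat\beta-f,Xh\rangle\le\Delta\|Xh\|_2$, where $\Delta$ is the bracket in (1.7). Finally,

$$\|X\hat\beta-f\|_2^2-\|Xb-f\|_2^2=2\langle X\hat\beta-f,Xh\rangle-\|Xh\|_2^2\le\Delta^2.\qquad\square$$

*Unknown sparsity.* Lepski's rule, used in the same way as in [2], removes the need to know $S$. For each $S_j=2^j\le p$, put $L_j=\log(ep/S_j)$ and $\Delta_j=13\sqrt{S_jL_j}$. Let $\hat\beta_j$ be the lasso estimate with $\lambda=2\sqrt{2L_j}$. Select the least $j$ such that $\|X\hat\beta_j-X\hat\beta_l\|_2\le2\Delta_l$ for all $l>j$.

Suppose that $\beta$ is supported on a $(1/5)$-compatible set of size $S\le p/2$, and let $j_0$ be the least index with $S_{j_0}\ge S$. Apply (1.7) with $a=1$, $S'=S_l$ and $t=3S_lL_l$. With probability at least $1-p^{-2}$, we get $\|X\hat\beta_l-X\beta\|_2\le\Delta_l$ for every $l\ge j_0$. As $\Delta_l$ is increasing, the selected index is at most $j_0$. Its error is therefore at most $3\Delta_{j_0}\le C\sqrt{SL}$.

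### 3.3. Proof of Theorem 1.3.

Define

$$\mathcal T=\{h:\ \|h\|_1+\sqrt S\,\|Xh\|_2\le1\},\qquad Z(I)=\sup_{h\in\mathcal T}\|(Hh)_I\|_1.$$

We claim that a set $I$ of size $S$ with $Z(I)\le\varepsilon$ is $\varepsilon$-compatible. For a sign vector $s$ supported on $I$,

$$\|Xs\|_2^2=S+\langle s,Hs\rangle\le S+\varepsilon\big(S+\sqrt S\,\|Xs\|_2\big),$$

so $\|Xs\|_2\le(1+\varepsilon)\sqrt S$. Hence $\|(Gh)_I\|_1\le(1+\varepsilon)\sqrt S\,\|Xh\|_2$ for every $h$. Since $h=Gh-Hh$, inequality (1.6) follows.

From now on, let $I=\{i:\delta_i=1\}$. This set has at least $S$ elements with probability at least $1/2$, and $Z$ is increasing under inclusion. It therefore suffices to prove that

$$\mathbb P(Z(I)>\varepsilon)\le p^{-3}.\tag{3.4}$$

The next step replaces arbitrary signs with random ones. The seminorm $\|w\|_*=\sup_{h\in\mathcal T}\langle h,w\rangle$ obeys

$$\|w\|_*\le\|w\|_\infty,\qquad\|Gw\|_*\le\|Xw\|_2/\sqrt S.\tag{3.5}$$

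For $h\in\mathcal T$, we have

$$\delta\|Hh\|_1\le\delta\|h\|_1+\delta\sqrt{pB}\,\|Xh\|_2\le\sqrt\theta.$$

Let $P_0=\operatorname{diag}(\delta_i)$. Applying (3.1) to $\mathcal A=H\mathcal T$ gives

$$\mathbb E\,\Phi\big((Z(I)-\sqrt\theta)_+\big)\le\mathbb E\,\Phi\big(4\|HP_0\xi\|_*\big).\tag{3.6}$$

*Under condition (1.4).* Put $\bar\mu=\mu+\theta^{1/4}$, $\ell=\frac12\log(1/\theta)$ and $\gamma=\ell/(4\bar\mu)$. Since $\cosh(\ell x)-1\le x^2e^\ell$ for $|x|\le1$, each coordinate obeys

$$\mathbb E\exp\big(\pm4\gamma(HP_0\xi)_j\big)\le\exp\big(\theta e^\ell/\bar\mu^2\big)\le e.$$

Take $\Phi(x)=e^{\gamma x}$ in (3.6) and use the first bound in (3.5). This gives $\mathbb P(Z(I)>\sqrt\theta+x)\le2ep\,e^{-\gamma x}$. With $x=6\log p/\gamma\le96c_0\varepsilon$, we obtain (3.4).

*Under condition (1.3).* Here $\|HP_0\xi\|_\infty$ can be of order $\sqrt{\theta\log p}$, which is too large. We use the following estimate instead.

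**PROPOSITION 3.1.** *Suppose that $\kappa=\sqrt{\theta L}+\mu\log p\le1/8$. If $g$ is a standard Gaussian vector independent of $P_0$, then*

$$\mathbb E\|HP_0g\|_*\le163\,\kappa.$$

Jensen's inequality gives $\mathbb E\|HP_0\xi\|_*\le\sqrt{\pi/2}\,\mathbb E\|HP_0g\|_*$. Thus (3.6) with $\Phi(x)=x$ yields $\mathbb EZ(I)\le C\kappa$. For $h\in\mathcal T$, the entries of $Hh$ are at most $\mu$ in modulus. By (3.2),

$$Z(I)\le2C\kappa+3\mu\log p$$

with probability at least $1-p^{-3}$. This proves (3.4) when $c_0$ is small enough. $\square$

### 3.4. Proof of Proposition 3.1.

Most coordinates of $HP_0g$ are small. We remove the excess in the others by subtracting a vector in the range of $G$, which is inexpensive by (3.5). This creates new errors, which we remove in turn. The difficulty is that the corrected coordinates depend on $g$. We handle it by generating $g$ with a Brownian motion and making the corrections at stopping times.

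**Parameters.** The hypothesis gives $\delta\le\theta\le1/64$. Hence $3\le L\le2\log p$ and $B\le\min(e^L,p)$. Put $K=8\log p$ and

$$k_r=\frac{K}{32\cdot4^rL},\qquad q_r=\lceil k_r\rceil,\qquad v_r=\frac{5\kappa}{4^r\sqrt L},\qquad\tau_r=\frac{160\,\kappa}{2^r}.$$

Let $R$ be the least $r\ge1$ with $k_r\le1$. For $r\ge1$, we have

$$q_r\le\frac{3\log p}{L},\qquad\mu q_r\le\frac18,\qquad v_{r-1}^2\ge16^{1-r}e^{-L},\qquad\frac{\tau_r^2}{2v_{r-1}^2}=\frac K{k_r}.\tag{3.7}$$

**The construction.** Let $W(t)$, $0\le t\le1$, be a standard Brownian motion in $\mathbb R^p$, independent of $P_0$. We include $P_0$ in the filtration at time zero. Set $Y^0=HP_0W$.

Given $Y^{r-1}$, let $T_j^r$ be the first time at which $|Y_j^{r-1}|$ reaches $\tau_r$, or $\infty$ if there is none. Define

$$Q_j^r(t)=Y_j^{r-1}(t\wedge T_j^r),\qquad U^r=Y^{r-1}-Q^r,\qquad Y^r=HU^r.$$

Then $\|Q^r\|_\infty\le\tau_r$ and $Y^{r-1}=Q^r+GU^r-Y^r$. Use this identity for $r<R$, and use $Y^{R-1}=Q^R+U^R$ at the last level. By (3.5),

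$$\|Y^0(1)\|_*\le\sum_{r=1}^R\tau_r+\sum_{r=1}^{R-1}\frac{\|XU^r(1)\|_2}{\sqrt S}+\|U^R(1)\|_2.\tag{3.8}$$

Let $J_r=\{j:T_j^r\le1\}$, and let $P_r(t)$ be the coordinate projection onto $\{j:T_j^r<t\}\subset J_r$. This projection is predictable, and $dU^r=P_r\,dY^{r-1}$. Thus $dY^r=M_r\,dW$, where

$$M_0=HP_0,\qquad M_r(t)=HP_r(t)M_{r-1}(t),\qquad\|M_r(t)\|\le B^{r+1}.$$

For $s\in\mathbb R^p$, put

$$V_r(s)=\sup_{0\le t\le1}\|M_r(t)^*s\|_2.$$

The key point is that, on a fixed sparse vector, $V_r$ decays geometrically in $r$, although the bound on $\|M_r\|$ grows. Define $K_0=K$ and $K_r=K_{r-1}-16rLq_r$. For $1\le r<R$ we have $q_r\le2k_r$, so

$$K_r\ge K\Big(1-\sum_{i\ge1}i\,4^{-i}\Big)\ge K/2.$$

**LEMMA 3.2.** *For $0\le r<R$ and each fixed $s$ with at most $q_{r+1}$ nonzero entries,*

$$\mathbb P\big(V_r(s)>v_r\|s\|_2\big)\le e^{-K_r}.\tag{3.9}$$

*The probability is over both $P_0$ and $W$.*

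**PROOF.** Normalize $\|s\|_2=1$ and put $w=Hs$. Then $\|w\|_2\le B$ and $\|w\|_\infty\le\mu\sqrt{q_{r+1}}$. We use induction on $r$.

*The case $r=0$.* Since $\|Xs\|_2^2\le1+\mu q_1\le2$, we have the better bound $\|w\|_2^2\le(\sqrt{2B}+1)^2\le6B$. Apply (3.2) to the single sum $V_0(s)^2=\sum_i\delta_iw_i^2$. With probability at least $1-e^{-K}$,

$$V_0(s)^2\le12\theta+K\mu^2q_1\le12\theta+\frac{24(\mu\log p)^2}{L}\le v_0^2.$$

Now let $1\le r<R$, and assume the lemma at level $r-1$. Write

$$q=q_r,\qquad D=\lceil e^{7rL}\rceil,\qquad F=e^{8rLq},\qquad\alpha=2Fe^{-K_{r-1}}.$$

*Step 1: a fixed set contains few stopped coordinates.* We show that every fixed set $N$ with $|N|\le Dq$ obeys

$$\mathbb P(|J_r\cap N|\ge q)\le\alpha.\tag{3.10}$$

Let $\mathcal F$ be the family of vectors with entries in $\{0,\pm1\}$ that have at most $q$ nonzero entries, all in $N$. Then $|\mathcal F|\le(2eD)^q\le F$. By the induction hypothesis, outside an event of probability at most $Fe^{-K_{r-1}}$,

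$$V_{r-1}(u)\le v_{r-1}\sqrt q\qquad\text{for all }u\in\mathcal F.\tag{3.11}$$

For fixed $u\in\mathcal F$, the martingale $\langle u,Q^r(t)\rangle$ has quadratic variation

$$\int_0^1\big\|M_{r-1}(t)^*(\mathrm{Id}-P_r(t))u\big\|_2^2\,dt.$$

The vector $(\mathrm{Id}-P_r(t))u$ belongs to $\mathcal F$ at all times. So, on the event (3.11), this integral is at most $v_{r-1}^2q$.

If $|J_r\cap N|\ge q$, the signs of $q$ stopped coordinates form a vector $u\in\mathcal F$ with $\langle u,Q^r(1)\rangle=\tau_rq$. By (3.3), (3.7) and a union bound, this happens together with (3.11) with probability at most $Fe^{-Kq/k_r}\le Fe^{-K}$. This proves (3.10).

*Step 2: the variance contracts.* Order the coordinates by decreasing $|w_i|$, and divide them into consecutive blocks $N_0,N_1,\dots$ of size $Dq$; the last may be shorter. These blocks are deterministic. Call a block *crowded* if it contains at least $q$ elements of $J_r$. Regard $w_A$ as a vector in $\mathbb R^p$ that vanishes off $A$, and consider three events:

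1. The block $N_0$ is not crowded.
2. The sum of $\|w_{N_i}\|_2^2$ over the crowded blocks is at most $B^2/D$.
3. For every $A\subset N_0$ with $|A|\le q$, we have $V_{r-1}(w_A)\le v_{r-1}\|w_A\|_2$.

The first fails with probability at most $\alpha$, by (3.10). The second fails with probability at most $D\alpha$, by (3.10) and Markov's inequality. The third fails with probability at most $\alpha$, by the induction hypothesis and a union bound over at most $F$ sets. Since $2(D+2)\le F$, the total failure probability is at most $F^2e^{-K_{r-1}}=e^{-K_r}$.

Suppose that all three events hold. An uncrowded block $N_i$ with $i\ge1$ obeys

$$\|w_{N_i\cap J_r}\|_2^2\le q\max_{j\in N_i}w_j^2\le\frac{\|w_{N_{i-1}}\|_2^2}{D}.$$

At any time $t$, we can therefore write

$$P_r(t)w=w_A+w',\qquad A\subset N_0,\quad|A|\le q,\quad\|w'\|_2^2\le2B^2/D.$$

By (3.7), $\|w_A\|_2\le\sqrt q\cdot\mu\sqrt{q_{r+1}}\le1/8$. Consequently,

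$$\|M_r(t)^*s\|_2=\|M_{r-1}(t)^*(w_A+w')\|_2\le\frac{v_{r-1}}8+B^{r+1}\sqrt{2/D}.$$

The last term is also at most $v_{r-1}/8$, because $L\ge3$ gives

$$\frac{128B^{2r+2}}{v_{r-1}^2}\le8\cdot16^re^{(2r+3)L}\le e^{7rL}\le D.$$

Hence $V_r(s)\le v_{r-1}/4=v_r$, which completes the induction. $\square$

**Conclusion.** Let $1\le r\le R$. Apply Lemma 3.2 at level $r-1$ to the $j$th coordinate vector, and then apply (3.3) to $\pm Q_j^r$. This gives

$$\mathbb P(j\in J_r)\le e^{-K/2}+2e^{-K/k_r}\le\begin{cases}3\exp(-16\cdot4^rL),&r<R,\\3p^{-4},&r=R.\end{cases}$$

The Itô isometry and the bound $\|M_{r-1}\|\le B^r$ yield $\mathbb E\|U^r(1)\|_2^2\le B^{2r}\,\mathbb E|J_r|$. For $r<R$, it follows that

$$\mathbb E\|XU^r(1)\|_2^2\le3p\exp\big((2r+1-16\cdot4^r)L\big)\le3p\,4^{-r}e^{-2L}\le4^{-r}S\delta.$$

For the last level, we have $B^{2R}\le p^2$. This is clear if $R=1$. If $R\ge2$, then $k_{R-1}>1$, so $2RL\le4^RL<\log p$. Therefore

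$$\mathbb E\|U^R(1)\|_2^2\le3/p\le3\delta.$$

Taking expectations in (3.8), we obtain

$$\mathbb E\|Y^0(1)\|_*\le160\kappa+\sqrt\delta+\sqrt{3\delta}\le163\kappa.$$

Since $Y^0(1)$ has the law of $HP_0g$, the proposition is proved. $\square$

## 4. Discussion.

### 4.1. Connection with other works.

The analysis in [4] uses Tropp's bounds on random submatrices [23] and the least-squares dual certificate. This approach has been refined in several directions: sharper conditioning estimates [8], statistical incoherence conditions [1], a weak null space property [9], and nonuniform or coherence-rejective sampling of the support [17, 18]. To our knowledge, the resulting sparsity conditions all retain the factor $\log p$. The same factor, together with random signs, appears in the theorem of Candès and Romberg [5] on pairs of bases.

The closest work is that of Chen, Zhang, Ji, Dong and Liu [7]. They prove noiseless recovery of all vectors on a random support of linear size when $X$ consists of a fixed fraction of *randomly chosen rows* of a bounded unitary matrix, which may be complex. Their proof contains two ideas that we also use. One is the reduction of arbitrary signs to a Bernoulli–Gaussian vector, followed by concentration. The other is repeated clipping and correction of the error. Each of their rounds uses a fresh batch of random rows, as in the golfing scheme of Gross [12]. A deterministic design offers no such randomness, and Lemma 3.2 takes its place.

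The rate $S\log(p/S)$ for the lasso was established by Bellec, Lecué and Tsybakov [2] under a restricted eigenvalue condition over all sparse supports. That condition does not follow from (1.3). Su and Candès [20] obtained the constant $2$ for SLOPE with orthogonal and Gaussian designs.

Chandrasekaran, Meka and Stavropoulos [6] treat random supports and essentially arbitrary designs with a preconditioned estimator. At constant failure probability, their bound on the squared error is of order $S^2\sigma\|X\beta\|_2$, up to logarithmic factors. It applies to more designs than ours, but it is quadratic in $S$ and grows with the signal.

Several other ingredients have earlier sources. Symmetrization and contraction are classical tools for random subsets; see Talagrand [21]. Stopping the coordinates of a Brownian motion at a threshold recalls the discrepancy method of Lovett and Meka. The combination of the slab inequality with the distance to a convex set is also used in discrepancy theory [16]. The identity that gives leading constant one in Section 3.2 is used in [13].

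### 4.2. Our contribution.

The coherence property and a random support suffice to give a fixed design the order of sparsity and the prediction rate known for Gaussian designs. The main new step is Proposition 3.1. It constructs a dual certificate without fresh randomness in the design and without inverting any Gram submatrix.

Some questions remain. Section 2 does not determine the exact coherence threshold for every combination of $S$ and $\|X\|$. Even for bounded $\|X\|$, a gap of at most a factor $\log\log p$ remains when $p/S$ tends to infinity no faster than a power of $\log p$. We also do not extend the exact support recovery theorem of [4]; already for Gaussian designs, support recovery by the lasso requires $n$ to be of order $S\log(p-S)$ [25]. Finally, we do not know whether some other polynomial-time estimator attains the rate $S\log(ep/S)$ on random supports with no assumption on $X$.
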